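\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disp}{disp}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\let\al=\alpha
\let\be=\beta
\let\ga=\gamma
\let\de=\delta
\let\te=\theta
\let\la=\lambda
\let\si=\sigma
\let\om=\omega
\let\phi=\varphi
\let\ep=\varepsilon

\title[Strong property (T) for universal lattices]
{Universal lattices, representations of small exponential growth, and strong property (T)}
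\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the elementary group $\EL_n(\cO)$ has Lafforgue's strong property~(T) for every finitely generated commutative ring $\cO$ and every $n\ge18$. In particular, this holds for the universal lattices $\SL_n(\Z[x_1,\dots,x_k])$, with a bound on $n$ that does not depend on $k$. The proof compares word length in unipotent subgroups with the ranks of the Hankel forms attached to their characters.

It follows that every finitely generated linear group embeds in a finitely generated linear group with strong property~(T).
\end{abstract}
\maketitle

\section{Introduction}

Strong property~(T) was introduced by V.~Lafforgue \cite{La08} as an obstruction to the known approaches to the Baum--Connes conjecture. It extends Kazhdan's rigidity from unitary representations to representations whose norms grow exponentially at a small rate. The property and its Banach version have been used to construct superexpanders \cite{La08,La09} and in the work on Zimmer's conjecture \cite{BFH}.

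The discrete examples in the literature come from actions on symmetric spaces and locally finite buildings. Here we establish the property for elementary groups over arbitrary finitely generated commutative rings, where no such action is available.

\subsection*{Strong property (T)}
Let $\Gamma$ be a discrete group with a length function $\ell$, i.e., a non-negative symmetric subadditive function. Given $C\ge1$ and $s>0$, call a representation $\pi$ of $\Gamma$ on a Hilbert space \emph{$(C,s)$-bounded} if
$$
\|\pi(g)\|\le Ce^{s\ell(g)}\qquad(g\in\Gamma).
$$
Complete $\CC[\Gamma]$ in the norm $\sup_\pi\|\pi(\cdot)\|$, where $\pi$ runs over all $(C,s)$-bounded representations. The group $\Gamma$ has \emph{strong property~(T)} if for every $\ell$ there is $s>0$ such that, for every $C$, this completion contains an idempotent acting in each $(C,s)$-bounded representation as a projection onto the invariant vectors. It is essential that $s$ does not depend on $C$.

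All rings are unital, and $\EL_n(\cO)$ is the group generated by the elementary matrices $e_{ij}(f)$, $f\in\cO$. Recall that $\EL_n=\SL_n$ over $\Z[x_1,\dots,x_k]$ for $n\ge3$ \cite{Su}.

\begin{thm}\label{main}
Let $\cO$ be a finitely generated commutative ring and let $n\ge18$. Then $\EL_n(\cO)$ has strong property~\emph{(T)}. In particular, $\SL_n(\Z[x_1,\dots,x_k])$ has strong property~\emph{(T)} for all $k$.
\end{thm}

Strong property~(T) for higher rank simple groups over local fields and their cocompact lattices is due to Lafforgue \cite{La08}, Liao \cite{Li}, and de Laat and de la Salle \cite{LS15}. De la Salle \cite{Sa19} extended it to all their lattices, which covers rings such as $\Z$, $\Z[1/p]$ and $\mathbb F_p[t]$. Lattices on $\tilde A_2$-buildings are treated in \cite{LSW}.

For general rings, weaker properties have been obtained. Property~(T) for universal lattices was proved by Shalom and Vaserstein (see \cite{Sh}), and for noncommutative rings by Ershov and Jaikin-Zapirain \cite{EJ}. Mimura \cite{Mi} proved a fixed point theorem for affine actions of universal lattices ($n\ge4$) on Hilbert spaces with uniformly bounded linear part. Oppenheim obtained robust versions of~(T) over $\mathbb F_q[t_1,\dots,t_k]$ for large $q$ \cite{Op15}, and the fixed point property for isometric actions on uniformly convex spaces over all finitely generated commutative rings \cite{Op23}. None of these results provides a positive rate $s$ independent of $C$.

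Chatterji and Kassabov \cite[Question~7]{CK} ask whether $\EL_4(L)$ has strong property~(T) under suitable assumptions on the ring $L$. Theorem~\ref{main} answers the corresponding question for all finitely generated commutative rings when $n\ge18$, and the question as stated for $L=M_m(\cO)$, $m\ge5$. We do not treat $3\le n\le17$, general noncommutative rings, or Banach spaces.

\subsection*{Almost invariant averages}
From now on $n\ge18$, $k\ge1$, $R=\Z[x_1,\dots,x_k]$ and $G=\EL_n(R)$. We let $\ell$ be the word length with respect to $S=\{e_{ij}(\pm1),\,e_{ij}(\pm x_l)\}$, and subgroups of $G$ carry the restriction of $\ell$. The \emph{mass} of an element of $\CC[G]$ is the sum of its coefficients. Theorem~\ref{main} is deduced from the following statement.

\begin{thm}\label{aver}
There is $s>0$ with the following property. For all $C\ge1$ and $\ep>0$ there is $m\in\CC[G]$ of mass one such that $\|\pi(gm-m)\|\le\ep$ for all $g\in S$ and all $(C,s)$-bounded representations $\pi$.
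\end{thm}

As in \cite{La09,Op22,Op23,LS23}, cancellation comes from averaging in Heisenberg subgroups. The difficulty is that an average over polynomials of degree at most $D$ involves words much longer than $D$, while the cancellation is governed by the rank of a Hankel form, which can be small. So we sort characters by a \emph{height} that measures this rank. The main technical result, Theorem~\ref{bias}, together with a count of characters, shows that on vectors of height at most $\si$ the long words can be replaced by words of length $O(\si+D)$. This allows an induction on $D$, which produces vectors whose components decay exponentially in the height. On such vectors $G$ acts almost as a Steinberg group over a finite ring, and we conclude by averaging over that group.

Several other ideas are borrowed. Lemma~\ref{shear} is a transference argument in the sense of \cite{CW}. The measures in Theorem~\ref{bias} are analogues of the small-bias distributions of \cite{NN}. The observation that boundedly many symbols suffice in $K_2$ of a finite quotient of $R$ is due to Kassabov and Nikolov \cite{KN}. The passage from Theorem~\ref{aver} to Theorem~\ref{main} uses Lafforgue's linearization of affine actions \cite{La08} and the contraction criterion of \cite{Sa19b}. Strong property~(T) for $\SL_m(\Z)$, $m\ge3$ \cite[Th.~1.1]{Sa19}, is used as an input.

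Section~\ref{PR} introduces heights and contains estimates for a fixed degree. In Section~\ref{RV} we control their dependence on the degree. Theorems~\ref{main} and~\ref{aver} are proved in Section~\ref{PMR}. Three statements that involve no non-unitary representations are proved in the Appendix.

\section{Preliminary results}\label{PR}

\subsection*{Notation}
Let $R_D$ be the group of polynomials of total degree at most $D$. Fix a partition $\{1,\dots,n\}=I_1\sqcup I_2\sqcup I_3$ with $|I_a|\ge6$, and let $\Lambda=\prod_a\SL_{I_a}(\Z)$ be the block diagonal subgroup. For an additive subgroup $L\subset R$ and $a\ne b$, let $U_{ab}(L)$ be the abelian group generated by its \emph{entries} $e_{ij}(L)$, $i\in I_a$, $j\in I_b$. For an integer $D\ge2k$ and $\{a,b,c\}=\{1,2,3\}$ put
$$
K_{ab}(D)=\Lambda\,U_{ab}(R_D),\qquad
H_{abc}(D)=\Lambda\,U_{ab}(R_D)\,U_{bc}(R_D)\,U_{ac}(R_{2D}).
$$
The letter $K$ stands for any of these groups. The factors $U$ are its \emph{blocks}, and $K(q)$ is its subgroup of matrices congruent to $1$ modulo $q$. When $H=H_{abc}(D)$ is given, we write $X=K_{ab}(D)$ and $Y=K_{bc}(D)$.

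Fix a $(C,s)$-bounded representation $\pi$ of $G$ on a Hilbert space $V$ that has the trivial representation as a direct summand. We usually omit the symbol $\pi$. The letter $A$ denotes constants $\ge1$ that depend only on $n$, $k$ and, from Section~\ref{RV} on, the exponents of regularity. The letter $\kappa$ denotes constants that may also depend on $\pi$, $C$, $s$ and $D$. Both may change from line to line. Finitely many times we require $As$ to be small. These conditions on $s$ involve neither $C$ nor $D$ and are assumed throughout.

For a subgroup $N$, let $\sB(N)$ be the norm closure of the set of operators $\pi(m)$ with $m\in\CC[N]$ of mass one. A \emph{Kazhdan projection} for $N$ is an element $P\in\sB(N)$ such that $gP=Pg=P$ for all $g\in N$. It is a projection onto $V^N$, and it is unique because $P=PP'=P'$ for any two.

\subsection*{Heights of characters}
Let $\chi\colon R_D\to\TT$ be a character of finite order. For $i+j=D$ let $N_{ij}(\chi)$ be the order of the image of the map
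$$
R_i\to\Hom(R_j,\TT),\qquad f\mapsto\chi(f\,\cdot).
$$
Then $N_{ij}=N_{ji}$. The \emph{height} of $\chi$ is $h(\chi)=\log\max_{i+j=D}N_{ij}(\chi)$. We call the image for $i=\lfloor D/2\rfloor$ the \emph{middle image}.

\begin{lm}\label{cover}
If $e\le j\le L(e+1)$, then $R_j=\sum_\mu\mu R_e$ for a set of monomials $\mu\in R_{j-e}$ whose size is bounded in terms of $k$ and $L$.
\end{lm}
\begin{proof}
Homogenize with a variable $x_0$, and put $d=\lfloor e/(k+1)\rfloor+1$. Write $j-e$ as a sum of boundedly many positive integers $d_t\le d$. A monomial of degree greater than $e$ is divisible by some $x_i^d$. So from a monomial of degree $j$ we can successively split off factors $x_{i_t}^{d_t}$.
\end{proof}

We say that a character of $R$ has \emph{conductor} at most $M$ if it is trivial on an ideal of index at most $M$.

\begin{lm}\label{height}
Let $\chi,\chi'$ be characters of $R_D$ of finite order, and put $\rho=D/20k$.

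\emph{(A)} The order of $\chi$ is at most $e^{h(\chi)}$, and $h(\chi\chi')\le h(\chi)+h(\chi')$. For $f\in R_i$, the character $\chi(f\,\cdot)$ of $R_{D-i}$ has height at most $h(\chi)$.

\emph{(B)} The middle image has order at least $e^{h(\chi)/A}$.

\emph{(C)} If $h(\chi)\le\rho$, then $\chi$ agrees on $R_{D/2}$ with a unique character $\tilde\chi$ of $R$ of conductor at most $e^\rho$. A character of $R$ of conductor at most $e^{3\rho}$ that is trivial on $R_{D/4}$ is trivial.
\end{lm}
\begin{proof}
Part (A) follows from the definition. For (B), let $j\ge e=\lceil D/2\rceil$ and write $R_j=\sum\mu R_e$ by Lemma~\ref{cover}. For $f\in R_{D-j}$, the character $\chi(f\,\cdot)$ of $R_j$ is determined by the elements $\chi(f\mu\,\cdot)$ of the middle image.

(C) Let $m=\lfloor\rho/\log2\rfloor$. The images of the spans of $1,x_l,\dots,x_l^{j}$, $j\le m$, in $\Hom(R_{D/2},\TT)$ form a chain in a group of order at most $e^\rho$. Hence there is a monic $g_l\in\Z[x_l]$ of degree at most $m$ with $\chi(g_lR_{D/2})=1$. Define $\tilde\chi(f)$ as the value of $\chi$ on the remainder of $f$ modulo $g_1,\dots,g_k$. Division does not raise the total degree, so $\tilde\chi=\chi$ on $R_{D/2}$. Products of two remainders lie in $R_{2km}\subset R_{D/2}$. Therefore the ideal $\{f:\tilde\chi(fR)=1\}$ has index at most $e^{h(\chi)}$.

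Finally, the images of $R_0,R_1,\dots$ in a quotient ring of order $M$ increase strictly until they fill it. So $R_{\log_2M}$ maps onto this ring, and $3\rho/\log2\le D/4$. This gives the last assertion and uniqueness.
\end{proof}

The next two statements are proved in the Appendix.

\begin{pr}\label{count}
For all $D$ and $\si\ge0$, the group $R_D$ has at most $e^{A\si}$ characters of height at most $\si$.
\end{pr}

\begin{thm}\label{bias}
For all $D\ge2k$ and $t\ge1$ there is a probability measure $\nu$ on $U_{ab}(R_D)$, supported on elements of length at most $A(t+D)$, such that $|\int\chi\,d\nu|\le e^{-t}$ for every non-trivial character $\chi$ of order at most $e^t$.
\end{thm}

\subsection*{Averages along lines}
A \emph{line} is a group $U_{ab}(\Z f)\cong\Z^N$, where $f\ne0$. Unipotent elements of $\SL_3(\Z)$ are exponentially distorted \cite{LMR}, and $e_{il}(tf)=[e_{ij}(t),e_{jl}(f)]$. So on a fixed line, and on each $e_{ij}(\Z)$,
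\begin{equation}\label{poly}
\|\pi(t)\|\le\kappa(1+|t|)^{As}.
\end{equation}

For a trigonometric polynomial $\phi(\te)=\sum c_te^{2\pi it\te}$ and an invertible operator $z$, write $\phi(z)=\sum c_tz^t$. Let $\|\te\|$ be the distance from $\te$ to $\Z$, and put
$$
\Phi_T(\te)=\frac1T\sum_{0\le t<T}e^{2\pi it\te},\qquad
\om_T(\te)=\sup_\eta\frac1T\sum_{0\le b<T}|\Phi_T(\eta+b\te)|^2.
$$
We use the classical estimate
\begin{equation}\label{weyl}
\om_T(\te)\le A\Bigl(\frac1d+\frac d{T^2}\Bigr)\quad\text{if }\Bigl|\te-\frac jd\Bigr|\le\frac1{d^2},\ \gcd(j,d)=1.
\end{equation}
Indeed, $|\Phi_T(\eta)|\le\min(1,1/2T\|\eta\|)$. The points $\eta+b\te$ split into $O(1+T/d)$ sets that are $1/2d$-separated, and each set contributes $O(1+d/T)$ to the sum.

\begin{lm}\label{shear}
Let $x,y,z$ be invertible operators on a Hilbert space such that $z$ commutes with $x$ and $y$, and $xyx^{-1}=yz^q$ with $|q|\le T$. Suppose that $\|x^i\|\le L$ and $\|y^iz^j\|\le L$ for $|i|,|j|\le6T^3$. Let $\phi$ have degree at most $2T$. Then $\|\phi(z)\|\le2L^2\|\phi\|_\infty$ and, whenever $xv=v$,
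$$
\|\Phi_T(y)\phi(z)v\|\le2L^3\,\|v\|\,\sup_\te|\phi(\te)|\,\om_T(q\te)^{1/2}.
$$
\end{lm}
\begin{proof}
Let $F_b$ be finitely many trigonometric polynomials in two variables, of degree at most $3T^3$ in each. Put $u(i,j)=y^iz^jv$ for $|i|,|j|\le6T^3$ and $u=0$ elsewhere. For $|i|,|j|\le3T^3$, the vector $y^iz^jF_b(y,z)v$ is the value at $(i,j)$ of the Fourier multiplier $F_b$ applied to $u$. Summing over these $(i,j)$ and using Plancherel's theorem, we get
$$
\sum_b\|F_b(y,z)v\|^2\le4L^4\,\Bigl\|\sum_b|F_b|^2\Bigr\|_\infty\|v\|^2 .
$$
This gives the first assertion. If $xv=v$, then $\Phi_T(y)\phi(z)v=x^{-b}\,\Phi_T(yz^{bq})\phi(z)v$. Averaging the squared norms over $0\le b<T$ gives the second.
\end{proof}

The next two statements hold for any $(C,s)$-bounded representation of $K$.

\begin{lm}\label{erg}
Let $L\cong\Z^N$ be a line in a block of $K$. Let $\te$ be a character of $L$ with $\te^q=1$, and let $\xi$ be fixed by $\Lambda(q)$. Put $\Phi_T^\te=T^{-N}\sum_{t\in[0,T)^N}\overline{\te(t)}\,\pi(t)$. Then there is a vector $\xi_\te$, fixed by $\Lambda(q)$ and lying in the $\te$-eigenspace of $L$, such that
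$$
\|\Phi_T^\te\xi-\xi_\te\|\le\kappa T^{-1/8}\|\xi\|\qquad(T=2^j\ge q^8).
$$
Here $\kappa$ does not depend on $q$ or $\te$.
\end{lm}
\begin{proof}
Since $\Lambda(q)$ fixes $\te$, we may twist the representation of $\Lambda(q)L$ by $\bar\te$ and assume that $\te=1$. Put $\phi=\Phi_{2T}-\Phi_T$. Note that $\Phi_{2T}(y)=\Phi_T(y)(1+y^T)/2$. So $\Phi^1_{2T}-\Phi^1_T$ is a sum of $N$ terms $\pi(\mu)\Phi_T(y)\phi(z)$. Here $y,z$ are generators of $L$ in the same column, and $\mu$ is a probability measure on $[0,2T]^N$. An elementary matrix $x\in\Lambda(q)$ satisfies $xyx^{-1}=yz^q$.

We have $|\phi(\eta)|\le AT^{-1/4}$ unless $T^{-5/4}\le\|\eta\|\le T^{-3/4}$. In that range $\om_T(q\eta)\le AT^{-5/8}$, by \eqref{weyl} with $d=\lfloor1/\|q\eta\|\rfloor$. By Lemma~\ref{shear} and \eqref{poly},
$$
\|\Phi^1_{2T}\xi-\Phi^1_T\xi\|\le\kappa T^{As-1/4}\|\xi\|,
$$
which gives the convergence.

The limit $\xi_1$ is fixed by each $t\in L$, because $(t-1)\Phi^1_T$ has $\ell^1$-norm $O(1/T)$. For $\la\in\Lambda(q)$ put $\Phi'=\la\Phi^1_{T^2}\la^{-1}$. Then $\Phi'(1-\Phi_T^1)$ has $\ell^1$-norm $O(1/T)$, and so
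$$
\la\Phi^1_{T^2}\xi-\xi_1=\Phi'(1-\Phi^1_T)\xi+\Phi'(\Phi_T^1\xi-\xi_1)\to0 .\qedhere
$$
\end{proof}

\begin{co}\label{kazh}
The group $K$ has a Kazhdan projection.
\end{co}
\begin{proof}
By \cite[Th.~1.1]{Sa19}, applied to the three commuting factors, some element of $\sB(\Lambda)$ has range in the $\Lambda$-invariant vectors. Compose it with the maps $\xi\mapsto\xi_1$ of Lemma~\ref{erg} for the finitely many monomial lines of $K$. Do this block by block, beginning with $U_{ac}$ if $K=H_{abc}(D)$. Each line normalizes the group generated by the previous ones. So we obtain $P\in\sB(K)$ with $gP=P$ for all $g\in K$. The same argument for $g\mapsto\pi(g^{-1})^*$ gives $P'\in\sB(K)$ with $P'g=P'$, and $P=P'P=P'$.
\end{proof}

\subsection*{Vectors of bounded height}
Let $\tau$ be an irreducible unitary representation of $K$ that is trivial on some $K(q)$. The least such $q$ is its \emph{level}. Its \emph{height} $h(\tau)$ is the maximum of the logarithm of the level and of the heights of all characters that occur in the restrictions of $\tau$ to the entries of the blocks.

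Put $W_\infty(K)=\bigcup_qV^{K(q)}$, and let $W_\si(K)$ be the sum of its isotypic components of height at most $\si$. Then $W_0(K)=V^K$, and $W_\si(K)\subset W_\si(K')$ whenever $K'\subset K$ are two of our groups. For $w\in V^{K(q)}$ put
$$
|w|^2=\EE_{g\in K/K(q)}\|gw\|^2 .
$$
This defines a $K$-invariant pre-Hilbert norm on $W_\infty(K)$. The important feature of part (A) below is that it contains no $\kappa$.

\begin{pr}\label{norms}
\emph{(A)} On $W_\si(K)$, the ratio of the norms $|\cdot|$ and $\|\cdot\|$, in either order, is at most $2Ce^{As(\si+D)}$.

\emph{(B)} There are projections $p_\si\in\sB(K)$ onto $W_\si(K)$, commuting with $K$, such that $p_\si p_{\si'}=p_{\min(\si,\si')}$ and $\|p_\si\|\le\kappa e^{As\si}$.
\end{pr}
\begin{proof}
Let $q$ be divisible by all integers up to $e^\si$, and put $N=K(q)$ and $F=K/N$. Give $F$ the uniform probability measure. Let $\mathcal A\subset L^2(F)$ be the span of the coefficients of all $\tau$ with $h(\tau)\le\si$.

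We claim that $\dim\mathcal A\le e^{A\si}$. Consider the sum of those $\tau$ that have a given level $q'\le e^\si$. The image of $\CC[K]$ in it is spanned by products, in a fixed order, of the images of $\CC[\Lambda]$ and of the group algebras of the entries. The first has dimension at most $q'^{\,n^2}$, and the others at most $e^{A\si}$ by Proposition~\ref{count}. The claim follows.

Since $\Lambda$ has property~(T), it carries a probability measure supported on elements of length at most $At$ whose image in every unitary representation is within $e^{-t}$ of the projection onto the invariant vectors. Let $\nu$ be its convolution with the measures of Theorem~\ref{bias} for the blocks. The product of the averages over $\Lambda$ and over the blocks is the average over $K$. Hence $\|\tau(\nu)\|\le4e^{-t}$ for every non-trivial irreducible $\tau$ of level at most $e^t$.

For $f\in\mathcal A$, the function $|f|^2$ is a coefficient of a representation whose constituents have level at most $e^{2\si}$, and the product of the norms of the two vectors is $\dim\mathcal A\cdot\|f\|_2^2$. Taking $t=A(\si+1)$, we obtain
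\begin{equation}\label{frame}
\tfrac12\|f\|_2^2\le\int|f|^2\,d\nu\le2\|f\|_2^2\qquad(f\in\mathcal A).
\end{equation}
The same holds for $V$-valued functions. Applied to $g\mapsto gw$, it gives (A), because $\nu$ is supported on elements of length at most $A(\si+D)$.

(B) Let $K$ act on $L^2(F;V)$ by $(gf)(g')=\pi(g)f(g^{-1}g')$. Let $P$ be its Kazhdan projection. Applying Corollary~\ref{kazh} to the direct sum over $q$, we see that $\|P\|\le\kappa$ uniformly in $q$. Let $P_N$ be $|F|$ times the diagonal matrix entry of $P$ at the identity. It is a limit of elements of $\CC[N]$, whose masses tend to one, as the trivial summand of $V$ shows. So $P_N$ is the Kazhdan projection for $N$, and by uniqueness it commutes with $K$. Since $Pg=gP=P$, the function $Pf$ is $g\mapsto gw$ with $w=\EE_g\,g^{-1}P_Nf(g)$.

Put $\psi=\sum_{h(\tau)\le\si}\dim\tau\cdot\operatorname{tr}\tau$, a real function on $F$, and $p_\si=\EE_g\,\psi(g)gP_N$. This is a projection onto $W_\si(K)$ that does not depend on $q$, and only its norm remains to be estimated. Given $v\in V$, let
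$$
f(g)=\int\psi(g^{-1}g')\,g'v\,d\nu(g').
$$
This is the image of $g'\mapsto g'v$ under the adjoint of the restriction map $\mathcal A\otimes V\to L^2(\nu;V)$. By \eqref{frame}, $\|f\|_2\le\kappa e^{As\si}\|v\|$. For this $f$ we have $w=p_\si v$, so $|p_\si v|=\|Pf\|_2\le\kappa e^{As\si}\|v\|$. Now apply (A).
\end{proof}

For $H=H_{abc}(D)$ we write $p_\si$, $p_\si^X$, $p_\si^Y$ for the projections attached to $H$, $X$, $Y$, and $|\cdot|$ for the norm attached to $H$. Since $p_r^X$ and $p_r^Y$ lie in $\sB(H)$, they commute with $p_\si$. On $W_\infty(H)$ they act as isotypic projections, so they are orthogonal for $|\cdot|$. We use the same symbols for these isotypic projections in any representation of $H$ of finite level.

\begin{lm}\label{uncert}
In an irreducible representation $\tau$ of $H$ of finite level,
$$
\|p_r^Xp_r^Y\|\le e^{Ar-h(\tau)/A}.
$$
\end{lm}
\begin{proof}
Let $t$ be the largest height of a character of an entry of $Z=U_{ac}(R_{2D})$ occurring in $\tau$. The characters of $Z$ in $\tau$ form one $\Lambda$-orbit. By Lemma~\ref{height}(A), each of them restricts on some entry $e_{il}$ to a character $\chi$ with $h(\chi)\ge t/n^2$.

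Work in the corresponding eigenspace of $Z$, and let $E$ and $E'$ be eigenprojections of $U_{ab}(R_D)$ and $U_{bc}(R_D)$. Conjugating $E'$ by $e_{ij}(R_D)$, for a fixed $j\in I_b$, gives at least $N_{DD}(\chi)$ mutually orthogonal projections. They all have the same compression to the range of $E$. Hence $\|EE'\|^2\le1/N_{DD}(\chi)\le e^{-t/A}$, by Lemma~\ref{height}(B). By Proposition~\ref{count}, the ranges of $p^X_r$ and $p^Y_r$ each lie in a sum of at most $e^{Ar}$ eigenspaces. So $\|p_r^Xp_r^Y\|\le e^{Ar-t/A}$.

It remains to show that $h(\tau)\le A(r+t)$ if both projections are non-zero. Choose characters of $U_{ab}$ and of $U_{bc}$ occurring in $\tau$ whose entries have height at most $r$. All others are obtained from them by the action of $\Lambda$ and by shifts with characters $\chi(f\,\cdot)$, where $f\in R_D$ and $\chi$ comes from an entry of $Z$. By Lemma~\ref{height}(A), their entries have height at most $A(r+t)$, and all characters of all blocks have order dividing one number $q_1\le e^{A(r+t)}$. Moreover, $\Lambda(q_0)$ fixes a non-zero vector for some $q_0\le e^r$. So the normal subgroup $H(q_0q_1)$ fixes a non-zero vector, and therefore acts trivially.
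\end{proof}

\begin{pr}\label{apriori}
We have $\|(1-p_\si)p_r^Xp_r^Y\|\le\kappa e^{Ar-\si/A}$, and the same with $X$ and $Y$ interchanged.
\end{pr}
\begin{proof}
The two cases are symmetric. By Proposition~\ref{norms} and Lemma~\ref{uncert}, the required bound holds for $(p_{\si+1}-p_\si)p_r^Xp_r^Y$. So, fixing $r$, it suffices to show that the linear map
$$
\Theta\xi=\lim_{\si\to\infty}(1-p_\si)p_r^X\xi\qquad(\xi\in W_\infty(Y))
$$
is zero. Below $\kappa$ may depend on $r$ and on the vector $\xi$. For $\zeta\in W_{r'}(Y)$, $r'\ge r$, and all $\si$ we have
\begin{equation}\label{Theta}
\|\Theta\zeta\|\le\kappa e^{As\si}\|p_r^X\zeta\|+\kappa e^{Ar'-\si/A}\|\zeta\|.
\end{equation}

Suppose that $\Theta\xi\ne0$. Choose $q$ so that $Y(q)$ fixes $\xi$ and $X(q)$ acts trivially on $W_r(X)$. Let $f\in R_{2D}$ be a monomial, and let $z_1,\dots,z_N$ be the generators of the line $U_{ac}(\Z q^2f)$. Each $z=z_i$ is a commutator of elementary matrices $x\in X(q)$ and $y\in Y(q)$.

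Let $T$ be a large power of $2$, and put $Q=T^{1/8n^2}$. Let $\Psi(\eta)=\sum_{\eta_0}\Phi_T(\eta-\eta_0)$, where $\eta_0$ runs over the points of $\mathbb R/\Z$ of order at most $Q$. Then $\|\Psi\|_\infty\le2$ and
$$
|1-\Psi(\eta)|^2\,\om_T(\eta)\le A/Q .
$$
Indeed, take a reduced fraction $j/d$ with $d\le TQ$ and $|\eta-j/d|\le1/dTQ$. If $d\le Q$, then $|1-\Psi(\eta)|\le A/Q$. Otherwise \eqref{weyl} applies.

The range of $(p_r^X)^*$ is fixed by $x^*$. Applying Lemma~\ref{shear} to $(x^*)^{-1},y^*,z^*$ and taking adjoints, we get
$$
\|p_r^X(1-\Psi(z))\Phi_T(y)\|\le\kappa T^{As}Q^{-1/2}.
$$
The same lemma gives $\|\Psi(z)\|\le\kappa T^{As}$. Each $y$ fixes $\xi$ and commutes with all $z_i$. Telescoping, we obtain
$$
\bigl\|p_r^X\bigl(\xi-\Psi(z_1)\cdots\Psi(z_N)\xi\bigr)\bigr\|\le\kappa Q^{-1/4}.
$$
Now $\Psi(z_1)\cdots\Psi(z_N)=\sum_\te\Phi_T^\te$, a sum over at most $Q^{2N}$ characters of order at most $Q^N$, and $N\le n^2/4$. Put $\zeta=\xi-\sum_\te\xi_\te$. By Lemma~\ref{erg}, $\|p_r^X\zeta\|\le\kappa Q^{-1/4}$ and $\|\zeta\|\le\kappa Q$. Each $\xi_\te$ is fixed by $U_{bc}(qR_D)$ and by some $\Lambda(q')$ with $q'\le qQ^N$. So $\zeta\in W_{r'}(Y)$ with $r'=N\log Q+\kappa$. Taking $\si=A\log Q$ in \eqref{Theta} with $A$ large, we see that $\Theta\zeta\to0$ as $T\to\infty$.

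Hence $\Theta\xi_\te\ne0$ for some $\te$. The vector $\xi_\te\in W_\infty(Y)$ has a finite orbit under $U_{ac}(\Z f)$, and it is fixed by every element of $U_{ac}(R_{2D})$ that fixes $\xi$. Repeat this for all monomials $f$. We obtain a vector $\xi$ with $\Theta\xi\ne0$ that is fixed by $U_{bc}(qR_D)U_{ac}(qR_{2D})$, where $q$ has been replaced by a multiple. This subgroup is normal in $H$, so it also fixes $p_r^X\xi$. Then $p_r^X\xi$ is fixed by $H(q)$, and $\Theta\xi=0$, a contradiction.
\end{proof}

\section{Regular vectors}\label{RV}

For $0<\al\le1$ and $u\in V$ put
$$
\|u\|_{K,\al}=\max\Bigl\{\|u\|,\ \sup_{\si\ge0}e^{\al\si}\dist(u,W_\si(K))\Bigr\},\qquad
\|u\|_{D,\al}=\max_{a\ne b}\|u\|_{K_{ab}(D),\al}.
$$
We call $u$ \emph{regular} for $K$ with \emph{exponent} $\al$ if $\|u\|_{K,\al}<\infty$. Note that $\|u\|_{K',\al}\le\|u\|_{K,\al}$ if $K'\subset K$. Only finitely many exponents will be used, all depending only on $n$ and $k$, and $s$ is assumed small compared with them. We write
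$$
a\lesssim b\quad\text{if}\quad a\le(2Ce^{sD})^A\,b .
$$

\begin{thm}\label{smooth}
There is $\al_0>0$, depending only on $n$ and $k$, such that for each $D=2^{j}k$, $j\ge1$, there is $B_D\in\sB(G)$ with
$$
\|B_D\xi\|_{D,\al_0}\le\kappa_0(2C)^{Aj}e^{AsD}\|\xi\|\qquad(\xi\in V),
$$
where $\kappa_0$ does not depend on $D$.
\end{thm}

The proof rests on three lemmas. Call an operator $\phi$ on $W_\infty(K)$ a \emph{$K$-contraction} if on each $V^{K(q)}$ it agrees with an element of $\CC[K/K(q)]$ of $C^*$-norm at most one. Examples are the elements of $K$ and the operators $p_r$ and $1-p_r$. If $K'\subset K$, then a $K'$-contraction restricts to a $K$-contraction.

\begin{lm}\label{contr}
A $K$-contraction $\phi$ extends to regular vectors by $\phi u=\lim\phi p_\si u$, and $\|\phi u\|_{K,\al/2}\lesssim\|u\|_{K,\al}$. If $\phi$ vanishes on $W_r(K)$, then
$$
\|\phi u\|\lesssim e^{-3\al r/4}\|u\|_{K,\al}.
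$$
The extension is compatible with products and with inclusions $K'\subset K$.
\end{lm}
\begin{proof}
Write $u=\sum_{j\ge0}u_j$ with $u_j\in W_j(K)$ and $\|u_j\|\le3e^{-\al j}\|u\|_{K,\al}$. By Proposition~\ref{norms}(A), $\|\phi p_\si u_j\|\lesssim e^{Asj}\|u_j\|$ uniformly in $\si$. The operator $\phi p_\si$ is bounded on $V$, so $\phi p_\si u\to\sum_j\phi u_j$ by dominated convergence. All assertions follow from this series.
\end{proof}

By Lemma~\ref{uncert} and Proposition~\ref{apriori}, there is $\de\in(0,1/4]$, depending only on $n$ and $k$, such that for $r=4\de\si$
\begin{equation}\label{delta}
|p_r^Xp_r^Yy|\le e^{-4\de\si}|y|\quad(y\in W_\infty(H),\ p_\si y=0),\qquad
\|(1-p_\si)p_r^Xp_r^Y\|\le\kappa e^{-4\de\si}.
\end{equation}
In the next two proofs $r=4\de\si$ and $\al'=\de\al$, so that $3\al r/4=3\al'\si$.

\begin{lm}\label{hypo}
If $\|u\|_{X,\al}\le1$ and $\|u\|_{Y,\al}\le1$, then $\|u\|_{H,\de\al}\lesssim1$.
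\end{lm}
\begin{proof}
Put $a(\si)=\|(1-p_\si)u\|$. By Lemma~\ref{contr},
\begin{equation}\label{tails}
\|(1-p_r^X)u\|+\|(1-p_r^Y)u\|\lesssim e^{-3\al'\si}.
\end{equation}
So $\|u-p_r^Xp_r^Yu\|\le\kappa e^{As\si-3\al'\si}$, and \eqref{delta} gives $a(\si)\le\kappa e^{-2\al'\si}$. Hence
$$
M=\sup_{\si\ge\si_0}e^{\al'\si}a(\si)
$$
is finite. We now choose $\si_0\ge1/\de$ so that $M$ admits a bound without $\kappa$.

Let $\si\ge\si_0$, $w=p_{2\si}u$ and $y=(1-p_\si)w$. Since $|p_r^Xp_r^Yy|\le|y|/2$, we have
$$
|y|\le2|(1-p_r^X)y|+2|(1-p_r^Y)y|\le2|(1-p_r^X)w|+2|(1-p_r^Y)w|.
$$
The vector $u-w$ is the sum over $j\ge0$ of the vectors $(p_{2\si+j+1}-p_{2\si+j})u$, which have norm at most $2Me^{-\al'(2\si+j)}$. Applying Proposition~\ref{norms}(A) to each of them, we get
$$
\|(1-p_r^X)(u-w)\|\lesssim Me^{As\si-2\al'\si},
$$
and similarly for $Y$. Combine this with \eqref{tails}, and use Proposition~\ref{norms}(A) on $W_{2\si}(H)$. The result is
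$$
a(\si)\le\|y\|+a(2\si)\lesssim e^{As\si}\bigl(e^{-3\al'\si}+Me^{-2\al'\si}\bigr).
$$
Thus $M\le L(1+Me^{-\al'\si_0/2})$, where $L=(2Ce^{sD})^A$ does not depend on $\si_0$. Define $\si_0$ by $e^{\al'\si_0/2}=2L$. Then $M\le2L$. For $\si<\si_0$ we have $e^{\al'\si}\dist(u,W_\si(H))\le4L^2$.
\end{proof}

\begin{co}\label{stable}
We have $\|u\|_{2D,\de\al}\lesssim\|u\|_{D,\al}$. If $\phi$ is a $K_{ab}(D)$-contraction, then $\|\phi u\|_{D,\de^2\al/2}\lesssim\|u\|_{D,\al}$.
\end{co}
\begin{proof}
The first assertion follows from Lemma~\ref{hypo}, since $K_{ac}(2D)\subset H_{abc}(D)$. For the second, let $(a,b)=(1,2)$. By Lemmas~\ref{hypo} and~\ref{contr}, $\phi u$ is regular for $H_{123}(D)$ and $H_{312}(D)$ with exponent $\de\al/2$. These two groups contain all $K_{a'b'}(D)$ except $K_{21}(D)$. For the latter apply Lemma~\ref{hypo} to $H_{231}(D)$.
\end{proof}

Each use of Corollary~\ref{stable} lowers the exponent. The next lemma restores it, because the exponent in the conclusion does not depend on $\be$.

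\begin{lm}\label{renew}
Let $\|w\|_{Y,\al}\le1$. Then $\|p_0^Xw\|_{H,\de\al}\le\kappa$. If also $\|w\|_{H,\be}\le1$, then $\|p_0^Xw\|_{H,\de\al}\lesssim1$. The same holds with $X$ and $Y$ interchanged.
\end{lm}
\begin{proof}
Put $w'=(1-p_r^Y)w$. Then $\|w'\|\lesssim e^{-3\al'\si}$ and $p_0^Xw=p_0^Xp_r^Xp_r^Yw+p_0^Xw'$. The first assertion follows from \eqref{delta} and Proposition~\ref{norms}(B).

For the second, let $\si\ge1$, $d_\si=p_{\si+1}-p_\si$ and $\si'=4\si/\be$. Let $v$ be $w$ or $w'$. By Lemma~\ref{contr}, $\|v\|_{H,\be/2}\lesssim1$ and $\|(1-p_{\si'})v\|\lesssim e^{-\si}$. Hence
$$
|d_\si v|\le|p_{\si'}v|\lesssim e^{As\si}\bigl(\|v\|+e^{-\si}\bigr).
$$
By \eqref{delta},
$$
|d_\si p_0^Xw|\le e^{-4\de\si}|d_\si w|+|d_\si w'|\lesssim e^{As\si-3\al'\si}.
$$
By Lemma~\ref{contr} again, $\|p_0^Xw\|\lesssim1$ and $(1-p_\si)p_0^Xw=\sum_{j\ge0}d_{\si+j}p_0^Xw$. It remains to apply Proposition~\ref{norms}(A) and sum.
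\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Put $\al_0=\de^3$. Let $P_{ab}$ be the Kazhdan projection for $K_{ab}(D)$, and let $T_D=P_{12}P_{23}P_{31}$. We claim that
\begin{equation}\label{step}
\|T_Du\|_{D,\al_0}\le\kappa\|u\|\qquad\text{and, for $D\ge4k$,}\qquad\|T_Du\|_{D,\al_0}\lesssim\|u\|_{D/2,\al_0}.
\end{equation}
The vector $w_1=P_{31}u$ satisfies $\|w_1\|_{K_{31}(D),1}=\|w_1\|$. By Lemma~\ref{renew}, $w_2=P_{23}w_1$ is regular for $H_{231}(D)$ with exponent $\de$. Two more applications show that $T_Du=P_{12}w_2$ is regular for $H_{123}(D)$ and $H_{312}(D)$ with exponent $\de^2$. By Lemma~\ref{hypo}, it is regular for $H_{231}(D)$ with exponent $\de^3$. Using the first assertion of Lemma~\ref{renew} each time, we get the first bound in \eqref{step}.

If $\|u\|_{D/2,\al_0}\le1$, then Corollary~\ref{stable} and Lemma~\ref{hypo} give $\|w_i\|_{H,\be}\lesssim1$ for $i=1,2$ and all $H=H_{abc}(D)$, where $\be$ depends only on $\de$. So we may use the second assertion of Lemma~\ref{renew} each time, and this gives the second bound.

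Now take $B_D=T_DT_{D/2}\cdots T_{2k}$. The degrees add up to less than $2D$.
\end{proof}

\section{Proofs of the main results and an application}\label{PMR}

Consider words in letters $x_{ij}(f)$, where $i\ne j$ and $f$ lies in a commutative ring $\cO$. A \emph{move} replaces a subword by another according to one of the Steinberg relations
\begin{gather*}
x_{ij}(0)=1,\qquad x_{ij}(f)x_{ij}(f')=x_{ij}(f+f'),\\
x_{ij}(f)x_{i'j'}(f')=x_{i'j'}(f')x_{ij}(f)\quad(j\ne i',\ i\ne j'),\\
x_{ij}(f)x_{jl}(f')=x_{il}(ff')x_{jl}(f')x_{ij}(f)\quad(i\ne l).
\end{gather*}
These relations define the Steinberg group $\St_n(\cO)$. The following statement is proved in the Appendix.

\begin{pr}\label{words}
There is $L=L(n,k)$ with the following property. Let $\cO$ be a finite quotient ring of $R$ whose local factors have order at most $e^\la$, where $\la\ge1$. Then there is a non-empty finite family of words $(w_\te)$, and for each letter $x$ a permutation $\te\mapsto x\te$ of the index set, such that $xw_\te$ is transformed into $w_{x\te}$ by at most $L\la^2$ moves. All words involved have at most $L$ letters.
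\end{pr}

\begin{proof}[Proof of Theorem~\ref{aver}]
Take for $\pi$ a direct sum of $(C,s)$-bounded representations, including the trivial one, that realizes the supremum norm on $\CC[G]$. It suffices to find $B\in\sB(G)$ with $\|gB-B\|<\ep$ for all $g\in S$. Let $D=2^jk$ be large, and put $\rho=D/20k$.

\emph{Step 1: other partitions.} Call a linear map $\phi$ \emph{tame} if $\|\phi u\|_{D,\al/A}\lesssim\|u\|_{D,\al}$. Products of boundedly many tame maps are tame. By Corollary~\ref{stable}, $K_{ab}(D)$-contractions are tame. Hence so are the signed permutation matrices in $\SL_n(\Z)$, since the groups $U_{ab}(\Z)$ generate $\SL_n(\Z)$. Conjugating by these matrices, we see that $\|u\|_{D,\al}$ controls the regularity of $u$ for every permuted partition, with exponent $\al/A$. Likewise, the $K_{ab}(D)$-contractions for these partitions are tame.

\emph{Step 2: the operators $E_{ij}(f)$.} For $f\in R$, let $E_{ij}(f)$ act on the $\chi$-eigenspace of $e_{ij}(R_D)$, for $\chi$ of finite order, as the scalar $\tilde\chi(f)$ if $h(\chi)\le\rho$, and as $1$ otherwise; see Lemma~\ref{height}(C). This is a $K_{12}(D)$-contraction for any permuted partition with $i\in I_1$ and $j\in I_2$. So it extends to a tame map.

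Given $\si$, choose $m_\si\in\CC[e_{ij}(R_D)]$ whose Fourier transform is bounded by $2$ and takes the above values at the finitely many $\chi$ with $h(\chi)\le\si$. It has mass one. By Lemma~\ref{contr}, $m_\si u\to E_{ij}(f)u$ uniformly on $\{\|u\|_{D,\al}\le1\}$. So the extension does not depend on the partition. Moreover, if $B\in\sB(G)$ maps $V$ boundedly into the regular vectors, then $E_{ij}(f)B\in\sB(G)$.

The map $E_{ij}(f)$ depends only on the image of $f$ in $\cO=R/J$, where $J$ is the intersection of all ideals of index at most $e^\rho$. The ring $\cO$ is finite. Its local factors are quotients of rings $R/\mathfrak m^D$ with $|R/\mathfrak m|\le e^\rho$. A maximal ideal $\mathfrak m$ of $R$ has $k+1$ generators, so these factors have order at most $e^\la$ with $\la=D^{k+2}$. For a word $w$ over $\cO$, let $E(w)$ be the corresponding product of the maps $E_{ij}(f)$.

\emph{Step 3: relations.} The first three Steinberg relations hold exactly. For the third, use a partition with $i,i'\in I_1$ and $j,j'\in I_2$. For the fourth, take $i\in I_1$, $j\in I_2$, $l\in I_3$ and $H=H_{123}(D)$. We claim that this relation holds on $W_\rho(H)$.

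On $W_\rho(H)$, the three maps $E$ agree with the corresponding elementary matrices on $R_{D/2}$. So the relation holds for $f,f'\in R_{D/4}$. Let $v$ be a joint eigenvector of $E_{ij}(R)$ and $E_{il}(R)$, with characters $\tilde\eta$ and $\tilde\chi$, and let $f'\in R_{D/4}$. Every character of $E_{ij}(R)$ that occurs in $E_{jl}(f')v$ agrees with $\tilde\eta\,\tilde\chi(f'\,\cdot)$ on $R_{D/4}$, hence on $R$ by Lemma~\ref{height}(C). So the relation holds for all $f\in R$ and $f'\in R_{D/4}$. The same argument with the roles of $f$ and $f'$ interchanged proves the claim.

Let $\Delta$ be the difference of the two sides of this relation. Then $\Delta$ is tame, and $\Delta/2$ is an $H$-contraction vanishing on $W_\rho(H)$. By Lemmas~\ref{hypo} and~\ref{contr}, $\|\Delta u\|\lesssim e^{-D/A}\|u\|_{D,\al}$. The definition of the norms gives $\|v\|_{D,\be/2}^2\le\|v\|\,\|v\|_{D,\be}$. Hence
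$$
\|\Delta u\|_{D,\al/A}\lesssim e^{-D/A}\|u\|_{D,\al}.
$$
Therefore, if two words $w,w'$ with at most $L$ letters differ by a move, then
\begin{equation}\label{move}
\|E(w)u-E(w')u\|\lesssim e^{-D/A}\|u\|_{D,\al_0}.
\end{equation}
For $g=e_{ij}(f)\in S$, the difference $g-E_{ij}(f)$ vanishes on $W_\rho(K_{12}(D))$. So the same bound holds for $\|gE(w)u-E_{ij}(f)E(w)u\|$.

\emph{Step 4: averaging.} Let $(w_\te)$ be given by Proposition~\ref{words}, and put
$$
B=\EE_\te\,E(w_\te)B_D\in\sB(G).
$$
By \eqref{move} and Theorem~\ref{smooth}, for all $g\in S$,
$$
\|gB-B\|\le\kappa_0\,(2C)^{A\log D}\,D^{A}\,e^{AsD-D/A}.
$$
Here $A$ depends only on $n$ and $k$. If $s<A^{-2}$, then the right side tends to $0$ as $D\to\infty$, for every $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The group $\EL_n(\cO)$ is a quotient of $G$ for some $k$, and every length function on $G$ is dominated by $\ell$. So it suffices to treat $(G,\ell)$. Let $s$ be as in Theorem~\ref{aver}, and let $\pi$ be any $(C,s/2)$-bounded representation, on a space $V$. Put $\disp v=\max_{g\in S}\|\pi(g)v-v\|$. Then
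$$
\|\pi(g)v-v\|\le C\ell(g)e^{s\ell(g)/2}\disp v .
$$
If $\disp v\ne0$, the formula
$$
\pi_v(g)(w,t)=\Bigl(\pi(g)w+t\,\frac{\pi(g)v-v}{\disp v},\ t\Bigr)
$$
defines a $(C',s)$-bounded representation on $V\oplus\CC$, where $C'$ depends only on $C$ and $s$. Let $m$ be given by Theorem~\ref{aver} for $C'$ and $\ep=1/2$. Applying $\pi_v(gm-m)$ to $(0,1)$, we get
$$
\disp(\pi(m)v)\le\tfrac12\disp v .
$$
Also $\|\pi(m)v-v\|\le M\disp v$, where $M$ depends only on $m$, $C$ and $s$. So the powers $\pi(m^j)$ converge in norm, uniformly in $\pi$. The limit has range in $V^G$ and is the identity on $V^G$. Thus $\lim m^j$ is the required idempotent.
\end{proof}

Since Theorem~\ref{main} applies to every finitely generated commutative ring, it has the following consequence.

\begin{co}
Let $F$ be a field. Every finitely generated subgroup of $\mathrm{GL}_d(F)$ embeds in a finitely generated subgroup of $\SL_n(F)$ with strong property~\emph{(T)}, where $n=\max(18,d+1)$.
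\end{co}
\begin{proof}
Embed $\mathrm{GL}_d(F)$ in $\SL_n(F)$ by $g\mapsto\operatorname{diag}(g,\det g^{-1},1,\dots,1)$. Write the images of the generators as products of elementary matrices, and let $\cO$ be the ring generated by the entries of the factors. The subgroup lies in $\EL_n(\cO)$.
\end{proof}

\section{Appendix. Proofs of Proposition~\ref{count}, Theorem~\ref{bias} and Proposition~\ref{words}}

\subsection*{Counting characters}
For one variable, the number of Hankel matrices of a given rank over a finite field is classical; see \cite{GGR}. We need an upper bound in several variables.

\begin{lm}\label{modp}
For a prime $p$ and an integer $r\ge0$, there are at most $p^{Ar}$ characters $\chi$ of $R_D$ with $\chi^p=1$ and $h(\chi)\le r\log p$.
\end{lm}
\begin{proof}
Assume that $r\ge1$. Regard $\chi$ as a map to $\mathbb F_p$, and homogenize with a variable $x_0$. Put $e=\lfloor D/(k+2)\rfloor$. By Lemma~\ref{cover}, it suffices to count the restrictions of $\chi$ to $\mu R_e$ for one monomial $\mu$ of degree $D-e$. Some $x_j^e$ divides $\mu$. Let $t$ be the tuple of the $k$ ratios $x_i/x_j$, $i\ne j$, and put
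$$
\psi(\ga)=\chi(\mu x_j^et^\ga)\quad(|\ga|\le2e),\qquad Q=\{\ga\in\Z_+^k:|\ga|\le e\}.
$$
The symmetric matrix $(\psi(\al+\be))_{\al,\be\in Q}$ has rank at most $r$. We must count the possibilities for $\psi|_Q$.

Order $Q$ by degree and then lexicographically. Let $P$ be the set of $\al\in Q$ whose row is not in the span of the earlier rows. Then $|P|\le r$. Let $\Sigma$ be the union of the boxes $[0,\ga]$, $\ga\in Q$, in which $P$ has density at least $1/2$.

The pair $(\Sigma,\psi|_\Sigma)$ determines $\psi|_Q$. Indeed, suppose that $\psi$ and $\psi'$ give the same pair, and let $\ga\in Q$ be the first point where they differ. Since $\ga\notin\Sigma$, both $P$ and $P'$ have density less than $1/2$ in $[0,\ga]$. So $\ga=\al+\be$ with $\al\notin P$ and $\be\notin P'$. The submatrices formed by the rows up to $\al$ and the columns up to $\be$ are
$$
\begin{pmatrix}M&b\\c&\psi(\ga)\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}M&b\\c&\psi'(\ga)\end{pmatrix}.
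$$
There are a row $u$ and a column $v$ with $c=uM$, $\psi(\ga)=ub$, $b=Mv$ and $\psi'(\ga)=cv$. Then $\psi(\ga)=uMv=\psi'(\ga)$, a contradiction.

By Hardy's inequality, the maximal operator that takes a sequence $f\ge0$ to $i\mapsto\sup_{j\ge i}(j+1)^{-1}\sum_{l\le j}f(l)$ has norm at most $2$ on $\ell^2(\Z_+)$. Applying it in each coordinate to the indicator of $P$ gives a function that is at least $1/2$ on $\Sigma$. Hence $|\Sigma|\le4^{k+1}r$. The set $\Sigma$ is empty, or is connected and contains $0$. So there are at most $A^r$ possibilities for $\Sigma$, and at most $p^{Ar}$ for the pair.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
The middle image splits over the primes together with the character. So it suffices to show that at most $p^{Am}$ characters have a middle image $B$ of order $p^m$. Let $r_j$ be the minimal number of generators of $p^jB$, which is the middle image of $\chi^{p^j}$. Then $(r_j)$ is a partition of $m$, and there are at most $2^m$ of these.

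Suppose that $\chi$ and $\chi'$ give the same partition and have the same $p^{j+1}$-th power. Then the middle image of $(\chi/\chi')^{p^j}$ is an elementary abelian subgroup of a group with $2r_j$ generators. By Lemmas~\ref{height}(B) and~\ref{modp}, there are at most $p^{Ar_j}$ possibilities for $\chi^{p^j}$ once $\chi^{p^{j+1}}$ is known. Multiply these bounds over $j$.
\end{proof}

\subsection*{Short measures with small bias}
\begin{proof}[Proof of Theorem~\ref{bias}]
The block is abelian. So it suffices to construct boundedly many measures with the required support such that each $\chi$ has small integral against one of them, and to take their convolution.

Choose six ordered rows in $I_a$ and three ordered columns in $I_b$. They determine a subgroup $R^6\otimes\Z^3$ of $G$, on which $\EL_6(R)\times\SL_3(\Z)$ acts by conjugation. Let $e_1$ and $w$ be the first basis vectors of $R^6$ and $\Z^3$. For one of these choices, $\chi$ is non-trivial on $R_De_1\otimes w$.

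\emph{Step 1: charts.} Put $E=\lfloor D/2k\rfloor$ and $d=\lfloor E/20k\rfloor+1$. Let $R[z_l]$ be the ring obtained by adjoining a root of $z_l^2-x_lz_l+1$. The basis $1,z_l$ identifies $R[z_l]^3$ with $R^6$. Both $\EL_3(R[z_l])$ and multiplication by $z_l$ then act through $\EL_6(R)$. Note that $z_l^{\pm j}\in R_j+R_jz_l$, and that $z_l^j+z_l^{-j}$ is a monic polynomial of degree $j$ in $x_l$ for $j\ge1$. Put $u_l=z_l^d+z_l^{-d}$. For $y\in R^6\otimes\Z^3$ we have
\begin{equation}\label{mult}
\ell(z_l^{\pm j}y)\le\ell(y)+Aj,\qquad\ell(u_ly)\le2\ell(y)+Ad.
\end{equation}

A \emph{chart} is a tuple $(F;y_1,\dots,y_k)$ of one of two kinds.
\begin{enumerate}
\item In $R[z_1]$: $y_i=x_i$, and $F$ is a product of the $u_i$ with $\deg F\le D/2$.
\item In $R[z_l]$, with $z=z_l^{\pm1}$: $y_l=z^{-1}$, $y_i=x_iz^{-1}$ for $i\ne l$, and $F=z^ju$. Here $u$ is a product of the $u_i$ with $i\ne l$, we have $E\le j\le D-\deg u$, and $j$ is a multiple of $d$ or equals $D-\deg u$.
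\end{enumerate}
Since $d\ge D/A$, there are boundedly many charts, and each $F$ has boundedly many factors $u_i$. In each chart, $Fy^\ga$ has coordinates in $R_D$ for $|\ga|\le E$.

We claim that $R_De_1$ lies in the group generated by the vectors $Fy^\ga e_1$, over all charts and all $|\ga|\le k(d-1)\le E/20$. By induction on the degree, it suffices to obtain each monomial $x^\be\in R_D$ up to terms of lower degree. Write $\be_i=dn_i+\ga_i$ with $0\le\ga_i<d$. If $|\be|\le D/2$, take $\prod u_i^{n_i}x_i^{\ga_i}$. Otherwise some $\be_l\ge E$, and we take
$$
(z_l^{\be_l}+z_l^{-\be_l})\,u\prod_{i\ne l}x_i^{\ga_i},\qquad u=\prod_{i\ne l}u_i^{n_i}.
$$
Put $j_0=\be_l+\sum_{i\ne l}\ga_i$. Let $j$ be the minimum of $D-\deg u$ and of the least multiple of $d$ that is at least $j_0$. With $\ga_l$ redefined as $j-j_0\in[0,d)$, each of the two summands has the form $Fy^\ga$. This proves the claim.

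So in some chart the character $\psi(v)=\chi(Fv\otimes w)$ is non-trivial on a monomial vector of degree at most $E/20$. Here $v$ runs over the vectors of degree at most $E$ in $\Z[y_1,\dots,y_k]^3$, with the $y_i$ treated as formal variables. Extend $\psi$ to all of $\Z[y]^3$, trivially on the monomials of higher degree.

\emph{Step 2: a random walk.} Let $e_1,e_2,e_3$ be the basis of $\Z[y]^3$. A random step is the matrix $1+N$ defined as follows. Choose $l'\in\{1,2,3\}$ uniformly and independent fair bits $\ep_{il}$, and put
$$
Ne_{l'}=\sum_{l\ne l'}\sum_i\ep_{il}\,y_ie_l,\qquad Ne_l=0\quad(l\ne l').
$$
Let $g_0=1$ and $g_{j+1}=g_j(1+N)$, with independent steps. Put $\psi_j=\psi\circ g_j$, and let $v_j$ be the least degree of a monomial vector on which $\psi_j$ is non-trivial. Since $(1+N)^{-1}=1-N$, we have $|v_{j+1}-v_j|\le1$.

Given $g_j$, fix $y^\ga e_l$ of degree $v_j$ with $\psi_j(y^\ga e_l)\ne1$. An increase of $v_j$ requires $\psi_{j+1}(y^\ga e_l)=1$, and hence $l'=l$. Given $l'=l$, this has probability at most $1/2$, because the value either does not depend on the bits or changes when a certain bit is flipped.

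Suppose now that $v_j>0$, say $\ga_i>0$. If $l'\ne l$, then flipping $\ep_{il}$ changes $\psi_{j+1}(y^\ga y_i^{-1}e_{l'})$. So $v_j$ decreases with probability at least $1/3$. Thus the conditional expectation of $v_{j+1}-v_j$ is at most $-1/6$ if $v_j>0$, and at most $1/6$ if $v_j=0$.

Run independent walks of length $E$, with $T$ steps in total. Let $T_0$ be the number of times $0\le j<E$, over all walks, at which $v_j=0$. The sum of all increments is at least $-T/20$, since $v_0\le E/20$. By Azuma's inequality, outside an event of probability $e^{-T/A}$ this sum is at most $-T/6+T_0/3+T/20$. In that case $T_0\ge T/5$.

List the vectors $g_je_l$, for all walks, all $j<E$ and all $l$, in their natural order as $f_1,\dots,f_{3T}$. Outside the exceptional event, at least $T/5$ of the characters $\te_r=\chi(Ff_r\otimes\cdot)$ of $\Z^3$ are non-trivial.

\emph{Step 3: the measure.} Fix a finitely supported symmetric probability measure on $\SL_3(\Z)$ that has norm at most $1/10$ in every unitary representation without invariant vectors. Let $(h_r)$ be the corresponding random walk and $(\ep_r)$ fair bits, all independent of the previous choices. Let $\nu$ be the law of
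$$
F\sum_{r=1}^{3T}\ep_r\,f_r\otimes h_rw\in U_{ab}(R_D).
$$
The sum is a product of conjugates of elements of bounded length. The conjugating elements lie, in order, on a path of length $AT$ in $\EL_6(R)\times\SL_3(\Z)$, which retraces each walk $(g_j)$ at its end. So the sum has length at most $AT$. By \eqref{mult}, $\nu$ is supported on elements of length at most $A(T+D)$.

Let $q\le e^t$ be the order of $\chi$. Condition on the $f_r$, and put $m_r(h)=|1+\te_r(hw)|/2$ for $h\in\SL_3(\Z/q)$. Suppose that $\te_r$ has order $q'>1$. By M\"obius inversion, the sum of $\te_r$ over the unimodular vectors of $(\Z/q')^3$ is $0$ or $\pm1$, and there are at least $7$ such vectors. Hence the mean of $m_r^2$ is at most $4/7$. If $\mathcal M$ is the Markov operator of $(h_r)$ on $L^2(\SL_3(\Z/q))$, then
$$
\|m_r\mathcal M\|\le\sqrt{4/7}+1/10<9/10 .
$$
For the other $r$ this norm is at most one. The conditional expectation of $\chi$ is bounded in modulus by
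$$
\EE\prod_rm_r(h_r)=(\mathcal Mm_1\mathcal Mm_2\cdots m_{3T}\mathcal M1)(1).
$$
Since $|\SL_3(\Z/q)|\le q^9$, we conclude that
$$
\Bigl|\int\chi\,d\nu\Bigr|\le e^{-T/A}+q^{9/2}(9/10)^{T/5}.
$$
This is at most $e^{-t}$ for a multiple $T$ of $E$ with $T\le A(t+D)$.
\end{proof}

\subsection*{Words in Steinberg groups}
We use the following description of $K_2$ of a local ring, which goes back to Dennis and Stein; see \cite{KMS}, \cite[III.5.11]{We} and, for stability, \cite{Ka}. If $\cO$ is a commutative local ring and $n\ge3$, then the kernel of $\St_n(\cO)\to\SL_n(\cO)$ is central. It is generated by the symbols $\langle a,b\rangle$ with $1-ab$ invertible. A symbol is given by a fixed word with entries in $\Z[a,b,(1-ab)^{-1}]$, and
\begin{equation}\label{DS}
\langle a,b\rangle=\langle b,a\rangle^{-1},\quad
\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\quad
\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle.
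\end{equation}

\begin{proof}[Proof of Proposition~\ref{words}]
Call a transformation of words \emph{short} if it takes boundedly many moves. Each identity in \eqref{DS}, and the commutation of a symbol with a letter, is realized by a short transformation, uniformly over all commutative local rings. Similarly, two words of bounded length with the same image in $\SL_n(\cO)$ differ, after a short transformation, by a product of boundedly many symbols. Indeed, the existence of a transformation with given bounds is a first-order property of the entries. If there were no uniform bounds, an ultraproduct of counterexamples would be a local ring contradicting the facts just quoted.

\emph{The local case.} Let $\cO$ be local with maximal ideal $\mathfrak m=(b_1,\dots,b_{k+1})$. Let $b_0$ lift a generator of the multiplicative group of $\cO/\mathfrak m$. For $b\in\cO$, the set $\Gamma_b=\{a:1-ab\text{ is invertible}\}$ is a group under $a+a'-aa'b$, and $a\mapsto\langle a,b\rangle$ is a homomorphism. Put $\Gamma=\prod_i\Gamma_{b_i}$, and let $N(\mathbf a)=\prod_i\langle a_i,b_i\rangle$ for $\mathbf a\in\Gamma$. We claim that each symbol $\langle a,b\rangle$ can be transformed into some $N(\mathbf a)$ by $O(\la^2)$ moves through words of bounded length.

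First let $b=\prod b_i^{j_i}$ be a monomial. We may assume that $j_i\le|\cO|$. If some $j_i$ is odd, write $b=b'b_i$ and use $\langle a,b\rangle=\langle ab',b_i\rangle\langle ab_i,b'\rangle$. If $b=b'^2$, use $\langle a,b\rangle=\langle ab',b'\rangle^2=\langle a',b'\rangle$. Each factor $\langle\,\cdot\,,b_i\rangle$ is absorbed at once into a single word $N(\mathbf a)$. After $O(\la)$ short transformations only $\langle a',1\rangle=1$ remains.

For general $b$, refine the $\mathfrak m$-adic filtration to a composition series $\cO=J_0\supset J_1\supset\cdots$ in which each $J_i/J_{i+1}$ is generated by a monomial. If $b\in J_i\setminus J_{i+1}$, there is a monomial $\mu\equiv b\pmod{J_{i+1}}$. Then $1-a\mu$ is invertible, and
$$
\langle a,b\rangle=\langle a,\mu\rangle\langle a,b'\rangle,\qquad b'=\frac{b-\mu}{1-a\mu}\in J_{i+1}.
$$
Absorb the first factor and continue with the second. The series has length $O(\la)$, and the claim follows.

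By Gaussian elimination, each $g\in\SL_n(\cO)$ is represented by a word $w_g$ of bounded length. For $\te=(g,\mathbf a)\in\SL_n(\cO)\times\Gamma$ put $w_\te=w_gN(\mathbf a)$. By the claim, $xw_g$ is transformed into $w_{xg}N(\mathbf a_{x,g})$ for some $\mathbf a_{x,g}\in\Gamma$. So the permutation $x\te=(xg,\mathbf a_{x,g}\mathbf a)$ has the required property.

\emph{The general case.} Let $\cO=\prod_\iota\cO_\iota$ with $\cO_\iota$ local. Given words $w_\iota$ over $\cO_\iota$ of uniformly bounded length, pad them with letters $x_{ij}(0)$ to one fixed sequence of index pairs. They then combine into one word over $\cO$ of bounded length.

Suppose that each $w_\iota$ undergoes at most one move. Then the combined word undergoes a short transformation. To see this, sort the indices $\iota$ by the sequence of index pairs of $w_\iota$ and by the type and place of the move. This gives boundedly many classes, corresponding to orthogonal idempotents $e$. Letters from different classes commute by a short transformation. For opposite index pairs, first write $x_{ij}(ea)$ as the commutator of $x_{il}(ea)$ and $x_{lj}(e)$. So we can separate the classes, make the move in each class, and recombine. In the same way, prefixing a letter to a combined word agrees, up to a short transformation, with prefixing its components.

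Now take the product of the local index sets, and perform the local transformations simultaneously.
\end{proof}

\end{document}
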